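# Genericity of black holes and naked singularities in fluid collapse with an equation of state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the final states of spherical collapse for a perfect fluid with a fixed barotropic equation of state and positive sound speed, treating the Einstein equations as an initial value problem. We first examine how pressure affects the central naked singularity of inhomogeneous dust. Under a regularity condition on the sound speed, a singularity with the generic dust profile occurs if and only if $\int^\infty p\,\rho^{-11/6}d\rho<\infty$. It is then visible, and nonlinearly stable within spherical symmetry. The condition holds for Hagedorn matter and for $p\sim\rho^\gamma$ with $\gamma<5/6$. We then show that, for each such fluid, black holes and globally naked singularities both arise from open sets of smooth asymptotically flat data. Near a critical datum these two sets together are dense, and each has positive measure.

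## I. Introduction

This work has two aims. The first is to decide which equations of state preserve the naked singularity of inhomogeneous dust collapse. The second is to prove that, for one and the same fluid, black holes and naked singularities both arise from open sets of Cauchy data.

A homogeneous dust cloud collapses to a black hole [1], in agreement with cosmic censorship [2]. In the inhomogeneous Lemaître–Tolman–Bondi (LTB) models the center typically becomes singular first, and light escapes from it [3–5]. It has long been asked whether this survives the inclusion of pressure.

Joshi, Malafarina and Saraykar [6] studied the question for perfect fluids. They call an outcome generic if it comes from an open set of positive measure, and they argue that both outcomes are generic in this sense. In their analysis the mass function is prescribed for the whole evolution, in place of an equation of state, and the existence of an expandable singularity curve is assumed. Their open sets therefore consist of trial functions, and the visibility they obtain is local. The treatments of barotropic fluids in [7, 8] also assume regularity up to the singularity.

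Less has been proved about the initial value problem with pressure. Fluids with bounded pressure can form naked shell crossings at positive radius [9]. For $p=k\rho$ with small $k$, Ori and Piran [10] found a self-similar central naked singularity, and Guo, Hadžić and Jang [11] constructed it rigorously. Its radial stability is supported numerically [12] and proved in the Newtonian limit [13], but it remains open in general relativity [14]. It is unstable under rough gravitational perturbations [15]. Newtonian collapse that approaches dust was constructed in [16], for specially flat profiles.

We prove three results.

1. If the pressure satisfies
$$\int^\infty p(\rho)\,\rho^{-11/6}\,d\rho<\infty ,\tag{S}$$
then the LTB singularity is nonlinearly stable, both under the introduction of this pressure and under spherical perturbations of the data, and it remains naked (Theorems 1 and 2).
2. For each such fixed equation of state, an open set of asymptotically flat data splits into a nonempty open set of black holes, a nonempty open set of globally naked singularities, and a nowhere dense critical set (Theorem 3).
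3. If (S) fails, no solution approaches the generic dust profile (Theorem 4).

The precise conditions on the fluid are in Section II B. To our knowledge, the literature contains no earlier proof that an open set of smooth data forms a central naked singularity in a relativistic fluid with positive sound speed.

Several ingredients are borrowed. We use the scale factor as a time coordinate, as in [6, 7]. The limiting profile is Penston's cold collapse [17]. The exponent $5/6$ is suggested by comparing sound-crossing and free-fall times in that solution (see also [18]), and we claim no novelty for this scaling. The damping of high derivatives in similarity variables is used as in [19]. Matching to an exterior through data on a light cone follows the idea of [11].

Section II sets up the equations. Section III treats pressure perturbations of dust, and Section IV treats genericity. Section V proves that (S) is necessary and gives examples. Section VI contains final remarks.

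## II. Dynamics of the collapsing fluid

### A. Einstein equations

We set $8\pi G$ and the speed of light equal to one. In comoving coordinates the metric is
$$ds^2=-N^2dt^2+(R'/\Gamma)^2dr^2+R^2d\Omega^2 .$$
With $U=\dot R/N$ and the Misner–Sharp function $F$, the field equations are [20]
$$F'=\rho R^2R',\quad \dot F=-pR^2\dot R,\quad \frac{N'}{N}=-\frac{p'}{\rho+p},\quad \dot\Gamma=\frac{U\Gamma N'}{R'},\quad \Gamma^2=1+U^2-\frac FR. \tag{2.1}$$
For $p=p(\rho)$, define the particle density $n$, the enthalpy $h$ and the sound speed $c$ by
$$\frac{dn}{n}=\frac{d\rho}{\rho+p},\qquad h=\frac{\rho+p}{n},\qquad c^2=\frac{dp}{d\rho}=\frac{d\log h}{d\log n}.$$
We choose $t$ so that $N=1/h$. Then (2.1) gives particle conservation and the Euler equation,
$$\frac{nR^2R'}{\Gamma}=r^2f(r),\qquad h\dot U=-\frac{\Gamma^2c^2(\log n)'}{R'}-\frac{F}{2R^2}-\frac{pR}{2}. \tag{2.2}$$

We use the standard theory of quasilinear symmetric hyperbolic systems [21, 22] in the following form. Smooth data on a surface that is spacelike for the system have a smooth local solution, unique in the domain of dependence. The solution continues while it is bounded in $C^1$ and takes values in a compact subset of the hyperbolic range. On compact parts of the domain of dependence it depends continuously, in $C^\infty$, on the data and on the initial surface. We call the last property Cauchy stability.

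### B. Regularity and energy conditions

We impose three conditions on the fluid.

- **(E1)** The pressure is smooth for $\rho>0$, with $p(0)=0$ and $0<c^2<1$. Thus $0\le p\le\rho$, and all the usual energy conditions hold.
- **(E2)** For large $n$, $|(n\,d/dn)^i\log c|\le C_i$ for every $i\ge1$.
- **(E3)** For some integer $j\ge1$, $h$ is a smooth even function of $z=n^{1/j}$ near $z=0$, with $h(0)>0$ and $h_{zz}(0)>0$.

Condition (E3) holds, for example, for a degenerate neutron gas, with $j=3$. It is needed only in Section IV.

Since $p$ increases, (S) is equivalent to $\int^\infty\rho^{-5/6}dp<\infty$. This in turn is equivalent to
$$\int^\infty c^2\,n^{1/6}\,\frac{dn}{n}<\infty. \tag{2.3}$$
Indeed, either condition makes $h$ bounded, so that $\rho$ and $n$ are comparable, and $dp=hc^2dn$. When (S) holds we normalize $n$ so that $h(\infty)=1$. Together with (E2), it gives $c\to0$ and $p/\rho\to0$ at high density.

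### C. Evolution in the scale factor

Write $R=rv$, $U=ru$ and $F=r^3M$, and assume $u<0$. We use $(r,v)$ as coordinates, with subscripts for the corresponding partial derivatives. Define $Q$ by
$$dt=h\,(dv/u+Q\,dr). \tag{2.4}$$
The fluid velocity is $e_0=u\partial_v$, and a prime is the derivative along $e_1=\partial_r-uQ\partial_v$. Hence
$$R'=v-ruQ,\qquad \Gamma^2=1+r^2(u^2-M/v),\qquad n=\frac{f\Gamma}{v^2R'}.$$
Put $\alpha=c^2(\log n)'/r$. The mass equation, the Euler equation and the closedness of (2.4) read
$$M_v=-pv^2,\qquad uu_v=-g-\frac{\Gamma^2\alpha}{R'},\qquad Q_v=\Big(\frac1u\Big)_r+\frac{r\alpha}{u}, \tag{2.5}$$
where $g=M/(2v^2)+pv/2$.

To compute $\alpha$, we expand $(\log n)'=f_r/f+\Gamma'/\Gamma-2v'/v-R''/R'$. The constraint $F'=\rho R^2R'$ gives
$$\Gamma\Gamma'/r=u^2+ruu'-\tfrac12\rho vR'+MR'/(2v^2).$$
Also $v'=-uQ$ and $R''=-2uQ-rQu'-ruQ'$, while (2.5) gives
$$u'=u_r+Q(g+\Gamma^2\alpha/R'),\qquad Q'=Q_r+Qu_r/u-rQ\alpha .$$
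Collecting terms, we find
$$\Big(1-\frac{c^2\Gamma^2Q^2}{R'^2}\Big)\frac{\alpha}{c^2}=\frac{u}{R'}\Big(Q_r+\frac{4Q}{r}\Big)+\Big(\frac{ru}{\Gamma^2}+\frac{2Q}{R'}\Big)u_r+L, \tag{2.6}$$
$$L=\frac{f_r}{rf}+\frac1{\Gamma^2}\Big(u^2-\frac{\rho vR'}2+\frac{MR'}{2v^2}\Big)+\Big(\frac{ruQ}{\Gamma^2}+\frac{Q^2}{R'}\Big)g-\frac{2u^2Q^2}{vR'} .$$

Conversely, take a solution of (2.5) with $\alpha$ defined by (2.6), and set $\mathcal C=F'-\rho R^2R'$. The constraint was used only in $\Gamma\Gamma'$, so
$$r\alpha=c^2\big[(\log n)'+\mathcal C/(2R\Gamma^2)\big].$$
Equations (2.5) give $[e_0,e_1]=-r\alpha e_0$ and $e_0\Gamma=-r\alpha U\Gamma/R'$. It follows that $e_0R'=U'-r\alpha U$ and $e_0\rho=-(\rho+p)(U'/R'+2U/R)$. Therefore
$$e_0\mathcal C=-R^2U(\rho+p)\big[c^2(\log n)'-r\alpha\big]=\frac{(\rho+p)c^2RU}{2\Gamma^2}\,\mathcal C .$$
If $\mathcal C$ vanishes initially, it vanishes everywhere. Then (2.4) is closed and defines $t$, and all of (2.1) holds.

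### D. Collapse final states

The expression $Q_r+4Q/r$ is a divergence in five dimensions. We therefore take an auxiliary variable $y\in\mathbb R^5$ and put
$$v=e^{-s},\qquad r=v^{3/4}|y|,\qquad A=a^2=vu^2\ \ (a>0),\qquad Z=v^{-3/4}Q\,y/|y| .$$
A regular center means that $A$, $M$ and $\phi=\log f$ are smooth radial functions and that $Z$ is a smooth radial vector field. Let $\nabla=\nabla_y$, and let
$$D=\partial_s+\tfrac34\,y\cdot\nabla ,$$
which is $-v\partial_v$ at fixed $r$. With $P=pv^3$ and $B=v\alpha$, equations (2.5) become
$$DM=P,\qquad DA=M-A+P+\frac{2\Gamma^2B}{J},\qquad DZ=\tfrac34Z+\nabla(A^{-1/2})+\frac{v^{1/2}B}{a}\,y. \tag{2.7}$$
Here
$$J=R'/v=1+a\,y\cdot Z,\qquad \Gamma^2=1+v^{1/2}|y|^2(A-M),\qquad n=v^{-3}f\Gamma/J .$$
Equation (2.6) becomes
$$B=\tilde\mu\Big(-\frac aJ\operatorname{div}Z+V\cdot\nabla A+\ell\Big),\qquad \tilde\mu=\frac{\mu}{1-\mu\Gamma^2|Z|^2/J^2},\qquad \mu=c^2v^{-1/2}, \tag{2.8}$$
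where
$$V=\frac{v^{1/2}y}{2\Gamma^2}-\frac{Z}{aJ},\qquad \ell=\frac{\partial_{|y|}\phi}{|y|}+\frac{|Z|^2}{2J}(M+P-4A)+\frac{v^{1/2}}{2\Gamma^2}(2A+M+P-hf\Gamma).$$
The constraint reads
$$3M+y\cdot\nabla M+P=hf\Gamma. \tag{2.9}$$

We call a collapse *asymptotically dust-like* if, for some $Y,m,\chi>0$,
$$(A,M,Z)\to(m,\,m,\,2\chi y)\quad\text{in } C^3(|y|\le Y)\ \text{ as } s\to\infty. \tag{2.10}$$
For dust, $\chi$ is the coefficient $\chi_2$ of [6] in the singularity curve $t_s(r)=t_0+\chi_2r^2+\dots$. A negative $\chi$ would make $J$ vanish, so that shells would cross before reaching the center.

## III. Pressure perturbations of dust collapse

### A. The Lemaître–Tolman–Bondi background

Take smooth even functions $M_d(r)$ and $b(r)$ on $[0,r_1]$, such that $3M_d+r\,dM_d/dr$, $M_d+b$ and $1+r^2b$ are positive. The dust solution has $h=1$, $P=B=0$ and
$$A_d=M_d+vb,\qquad t_d(r,v)=\int_v^1\frac{dw}{\sqrt{M_d/w+b}},\qquad Q_d=\partial_rt_d .$$
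We assume that $R'>0$ for $v>0$ and that $\chi_d=\frac12\partial_r^2t_d(0,0)>0$. An example is $M_d=1-r^2$, $b=0$, $r_1=1/2$. This solution satisfies (2.10) with $m_d=M_d(0)$.

Fix $Y$ with $\frac32\chi_d\sqrt{m_d}\,Y^2>1$. Fix a smooth function $\varrho(v)$ on $(0,1]$ with $d\varrho/dv>0$, $\varrho(1)\le r_1$, and $\varrho=Yv^{3/4}$ for small $v$. Our domain is $r\le\varrho(v)$. It can be chosen to contain any compact part of the dust spacetime with $r<r_1$.

At fixed $s$ the domain is a ball $|y|\le Y(s)$, and all norms below are taken on this ball. The radii $Y(s)$ lie in a compact subset of $(0,\infty)$, and
$$\tfrac34Y(s)-dY/ds\ge\text{const}>0. \tag{3.1}$$

We measure the distance from dust by
$$d(s)=\|(A-A_d,M-M_d)\|_{C^2}+\|Z-Z_d\|_{C^1}.$$
Choose $d_0>0$ so that, whenever $d\le d_0$ and $|\phi-\phi_d|\le1$, the quantities $A$, $\Gamma$, $J$ and $nv^3$ lie between fixed positive constants. Let $n_0$ be the lower bound for $nv^3$. We measure the pressure by
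$$\varepsilon=\frac{p(n_0)}{n_0}+\int_{n_0}^\infty c^2\Big(\frac n{n_0}\Big)^{1/6}\frac{dn}{n}.$$
Finally, put $\bar\mu(s)=v^{-1/2}c^2(n_0v^{-3})$ and
$$\mathcal N(s)=\|(A,M)\|_{H^k}+\|Z\|_{H^{k-1}}+\bar\mu^{1/2}\|\nabla^kZ\|_{L^2}.$$

### B. Stability under pressure

We now prove the following statement.

**Theorem 1.** *Fix the dust solution, the domain and the constants $C_i$. There is an integer $k$ such that, for every $K\ge1$, there are $\delta_0,K'>0$ with the following property. Let the fluid satisfy (E1), (S), and (E2) for $n\ge n_0$. Let smooth radial data at some $s_1\ge0$ satisfy (2.9) and*
$$\mathcal N(s_1)+\|\phi\|_{C^{k+2}}\le K,\qquad|\phi-\phi_d|\le1,\qquad d(s_1)+\varepsilon\le\delta\le\delta_0 .$$
*Then the solution exists for all $s\ge s_1$, satisfies $\mathcal N\le K'$ and $d\le K'\delta$, and is asymptotically dust-like.*

The proof is a continuity argument. Suppose that $\mathcal N\le K_*$ and $d\le d_0$ on some interval starting at $s_1$. Constants denoted $C$ do not depend on $K_*$, whereas those denoted $C_*$ may. We choose $k\ge9$ first, then $K_*$, and $\delta_0$ last.

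*The pressure terms.* Put $\bar P(s)=v^3p(n_0v^{-3})$. By the definition of $\varepsilon$, $\int_0^\infty\bar\mu\,ds\le\varepsilon$. By (E2), $|d\bar\mu/ds|\le C\bar\mu$. Also $\bar P(0)\le n_0\varepsilon$ and $d\bar P/ds\le-3\bar P+C\bar\mu$. Hence
$$\sup_s(\bar\mu+\bar P)+\int_0^\infty(\bar\mu+\bar P)\,ds\le C\varepsilon. \tag{3.2}$$

Call a function of $(s,y,A,M,Z)$ *tame* if its derivatives of order at most $k$ in $(y,A,M,Z)$ are bounded, uniformly in $s$, on the range allowed by $d\le d_0$. Since $D\phi=0$, the $C^{k+2}$ norm of $\phi$ does not grow. By (E2), the functions
$$\mu/\bar\mu,\quad\bar\mu/\mu,\quad\tilde\mu/\bar\mu,\quad(P-\bar P)/\bar\mu,\quad h,\quad V,\quad\ell$$
are tame.

*Hyperbolicity.* Radial fields satisfy $y\operatorname{div}Z=y\cdot\nabla Z+4Z$ and $y\,(V\cdot\nabla A)=(y\cdot V)\nabla A$. The last two equations of (2.7) can thus be written as
$$\begin{aligned}DA+\sigma_1\operatorname{div}Z+X_1\cdot\nabla A&=M-A+\bar P+G_1,\\ DZ+\sigma_2\nabla A+X_2\cdot\nabla Z&=\tfrac34Z+G_2,\end{aligned} \tag{3.3}$$
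with
$$\sigma_1=\frac{2a\Gamma^2\tilde\mu}{J^2},\qquad\sigma_2=\frac1{2a^3}-\frac{v^{1/2}\tilde\mu\,y\cdot V}{a},\qquad X_1=-\frac{2\Gamma^2\tilde\mu V}{J},\qquad X_2=\frac{v^{1/2}\tilde\mu\,y}{J},$$
$$G_1=P-\bar P+\frac{2\Gamma^2\tilde\mu\ell}{J},\qquad G_2=v^{1/2}\tilde\mu\Big(\frac{\ell y}{a}-\frac{4Z}{J}\Big).$$
Each of $\sigma_1$, $\sigma_2-1/(2a^3)$, $X_i$ and $G_i$ is $\bar\mu$ times a tame function.

Multiplying the equation for $Z$ by $\sigma=\sigma_1/\sigma_2$ makes the system symmetric hyperbolic, and $C^{-1}\bar\mu\le\sigma\le C\bar\mu$. The characteristic speeds differ from those of $D$ by $O(\bar\mu^{1/2})$. By (3.1), all characteristics leave the ball, so no boundary condition is needed. The system is $O(5)$-equivariant, so the local solution stays radial.

We also need the bound
$$|D\sigma|\le C_0\,\sigma,\qquad\text{with } C_0 \text{ independent of } k,\ K \text{ and } K_*. \tag{3.4}$$
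To see it, note that $\sigma$ equals $4A^2\Gamma^2\mu/J^2$ times a factor whose logarithmic $D$-derivative is $O(C_*\varepsilon)$. Moreover,
$$D\log\mu=\tfrac12+\frac{d\log c^2}{d\log n}\,D\log n .$$
By (2.7), the quantities $DA$, $DM$ and $DZ$ are bounded in terms of the background and $d_0$, up to $C_*\varepsilon$. This gives (3.4) once $\delta_0$ is small.

*High derivatives.* We use the Moser inequalities [22]. For tame $H$ and $i\le k$, they give
$$\|H\|_{H^i}\le C(1+\|(A,M,Z)\|_{H^i}),$$
$$\|[\nabla^k,H]\nabla w\|_{L^2}\le C\big(\|\nabla H\|_\infty\|w\|_{H^k}+\|H\|_{H^k}\|\nabla w\|_\infty\big).$$
Thus $\|H\|_{H^k}$ and these commutators, for $w=A$ or $Z$, are at most $C_*\bar\mu^{-1/2}$.

Apply $\nabla^k$ to the equations, using $\nabla^kD=(D+\frac{3k}4)\nabla^k$. With errors measured in $L^2$, we obtain
$$\begin{aligned}
(D+\tfrac{3k}4)\nabla^kM&=O(C_*\bar\mu^{1/2}),\\
(D+\tfrac{3k}4+X_1\cdot\nabla)\nabla^kA+\sigma_1\operatorname{div}\nabla^kZ&=\nabla^k(M-A)+O(C_*\bar\mu^{1/2}),\\
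(D+\tfrac{3(k-1)}4+X_2\cdot\nabla)\nabla^kZ+\sigma_2\nabla\nabla^kA&=O(C_*).
\end{aligned}$$
Define
$$e=|\nabla^kA|^2+|\nabla^kM|^2+\sigma|\nabla^kZ|^2,\qquad E=\int e\,dy .$$

The error in the third equation is paired with $\sigma\nabla^kZ$, whose norm is at most $C_*\bar\mu^{1/2}$. The two cross terms combine into $2\sigma_1\operatorname{div}(\nabla^kA\,\nabla^kZ)$. Integrating this and the $X_i$ terms by parts gives interior terms $O(C_*\bar\mu^{1/2})$ and boundary integrands at most $C_*\bar\mu^{1/2}e$. The boundary terms are absorbed by the outflow (3.1).

The divergence of $\frac34y$ contributes $\frac{15}4E$, and the term $\nabla^k(M-A)$ contributes at most $E$. Using (3.4), we find
$$\frac{dE}{ds}\le-\Big(\frac{3(k-1)}2-\frac{19}4-C_0\Big)E+C_*\varepsilon^{1/2}.$$
Fix $k$ so that the bracket is at least $1$. For small $\delta_0$ we then have $E\le CK^2$. Interpolation with the supremum norm gives $\|(A,M)\|_{H^k}\le C$.

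Next apply $\nabla^{k-1}$ to the last equation of (2.7). This gives
$$(D+\tfrac{3(k-2)}4)\nabla^{k-1}Z=\nabla^k(A^{-1/2})+O(C_*\bar\mu^{1/2}).$$
The right side is bounded in $L^2$ by $C$, and $\frac{3(k-2)}2>\frac{15}4$. The same integration therefore bounds $\|Z\|_{H^{k-1}}$ by $C$. Hence $\mathcal N\le K_1$, with $K_1\ge K$ independent of $K_*$. We take $K_*=2K_1$.

*Low derivatives.* Since $H^{k-1}\subset C^5$,
$$\|P\|_{C^4}+\|B\|_{C^4}\le C_*(\bar\mu+\bar P).$$
The curves $r=\text{const}$ stay in the domain towards the past. Integrating along them shows that $Dw+\beta w=H$ implies
$$\|\nabla^iw(s)\|_\infty\le e^{-(\beta+3i/4)(s-s_1)}\|\nabla^iw(s_1)\|_\infty+\int_{s_1}^se^{-(\beta+3i/4)(s-\tau)}\|\nabla^iH(\tau)\|_\infty\,d\tau. \tag{3.5}$$

Apply this to $M-M_d$ with $\beta=0$, and then to $A-A_d$ with $\beta=1$. By (3.2), both differences are $O(C_*\delta)$ in $C^2$. For $i=1,2$, the norms of their $i$-th derivatives also have $s$-integrals $O(C_*\delta)$.

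Since $\nabla A_d$ and $\nabla^2A_d$ are $O(v^{3/2})$, it follows that
$$\int\|\nabla^2(A^{-1/2}-A_d^{-1/2})\|_\infty\,ds\le C_*\delta .$$
Now (3.5), with $\beta=-\frac34$ and $i=1$, gives $\|\nabla(Z-Z_d)\|_\infty\le C_*\delta$. Both fields vanish at $y=0$, so $d\le C_*\delta\le d_0/2$. Both assumed bounds have been improved, and the solution exists for all $s\ge s_1$.

*The limit.* Apply (3.5) to the solution itself. For $1\le i\le4$, the norms of $\nabla^iM$ and $\nabla^iA$ are integrable in $s$ and tend to zero. It follows that $\nabla^2Z$ and $\nabla^3Z$ tend to zero. The central values of $M$ and $\nabla Z$ have integrable $s$-derivatives, so they converge. Finally, $(D+1)(A-M)=2\Gamma^2B/J$ gives $A-M\to0$.

Thus (2.10) holds with $|m-m_d|+|\chi-\chi_d|\le C_*\delta$, and Theorem 1 is proved.

In particular, take $s_1=0$ and $Z=0$, so that $R=r$ on an initial slice $t=0$. The theorem then covers every small smooth change of the initial density and velocity of the LTB cloud, together with every pressure law that has small $\varepsilon$ and obeys the given bounds in (E2).

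### C. Trapped surfaces and outgoing null geodesics

We next show that these singularities are visible, after decreasing $\delta_0$ if necessary.

**Theorem 2.** *The center becomes singular at a finite time $t_0$, with $(t_0-t)^2\rho(t,0)\to4/3$. An outgoing radial null geodesic $\mathcal H$ has its past endpoint at the singularity. Along it, $F/R\to0$, and the scalar curvature diverges like $R^{-12/7}$. The metric is smooth across $\mathcal H$.*

Integrate (2.4), first along the center and then at fixed $v$. With $y_*^2=2/(3\chi\sqrt m)$, this gives
$$t-t_0=\chi v^{3/2}\big(|y|^2-y_*^2+o(1)\big). \tag{3.6}$$
At the center, (2.9) reads $\rho v^3=3M$, and the stated density law follows. Throughout the domain, $F/R=v^{1/2}|y|^2M\to0$, so there are no trapped spheres at small $v$.

Outgoing rays satisfy $dt/dr=\Psi$, where $\Psi=hvJ/\Gamma$. Equivalently,
$$\frac{d\log|y|}{d\log r}=1-\tfrac34(J-1)+\tfrac34v^{1/4}\,\frac{a|y|J}{\Gamma}.$$
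By the choice of $Y$, the right side is negative at $|y|=Y$ for $v\le v_2$. Here $v_2$ depends only on the background. Thus rays cannot leave through the side of the domain while $v\le v_2$. We may take $v_2\le e^{-s_1}$.

Since $\partial_t=(a/h)v^{-3/2}D$ and $v\ge(r/Y)^{4/3}$, we also have
$$0<\Psi\le Cv,\qquad|\partial_t\Psi|\le Cv^{-1/2}\le Cr^{-2/3}. \tag{3.7}$$

Choose $r_2>0$ so small that $t(r,v_2)$ stays below $t_0$ by a fixed amount for $r\le r_2$. Consider a ray starting in the cap $\{v\le\bar v,\ |y|\le Y\}$, with $\bar v$ small. It has $t\ge t_0-C\bar v^{3/2}$, so it cannot reach $v=v_2$ before $r=r_2$. It therefore reaches $r=r_2$ inside the domain.

Two such rays differ in $t$ by $O(\bar v^{3/4})$ at $r=Y\bar v^{3/4}$. The Lipschitz bound in (3.7) is integrable in $r$, so Gronwall's inequality preserves this estimate up to $r_2$. We conclude that
$$\text{as }\bar v\to0,\text{ all rays starting in the cap converge to a single ray }\mathcal H. \tag{3.8}$$
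In particular, $\mathcal H$ is the limit of the rays that leave the regular center, and $t\downarrow t_0$ along it as $r\to0$.

On $\mathcal H$ we have $v\to0$, and (3.6) gives $v=O(r^{4/3})$. Then (3.7) gives $t-t_0=O(r^{7/3})$, and hence $|y|\to y_*$. Thus $R\asymp r^{7/3}$, and the scalar curvature satisfies $\rho-3p\asymp v^{-3}\asymp R^{-12/7}$.

By the Raychaudhuri equation, $R$ is concave in the affine parameter, so the singularity lies at finite affine distance. Finally, $\mathcal H$ lies in the interior of the smooth solution. This proves Theorem 2.

### D. Perturbations of a solution with pressure

Theorem 1 can be iterated. At any later level, its conclusion has the form of its hypothesis, with $K$ replaced by $K+K'+1$ and $\delta$ by $(K'+2)\delta$, and with strict inequalities.

Call a solution *stable* if it satisfies the hypotheses strictly, for some $K$, at all sufficiently small levels $v=\bar v$. Consider another solution that is $C^\infty$-close to a stable one near such a level curve. Label its shells on this curve by $r=R/\bar v$. It then satisfies the hypotheses there, so Theorems 1 and 2 apply to it.

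Start with $|\phi-\phi_d|\le\frac12$, and with $\delta$ small enough for three successive applications of Theorem 1. Then the original solution is stable, and so are all its sufficiently small perturbations.

## IV. Genericity of the two outcomes

We now fix one equation of state satisfying (E1)–(E3) and (S). No smallness is assumed. To decide what a distant observer sees, we must follow $\mathcal H$ out of the star.

### A. The space of initial data

We use the coordinates $(t,R)$, as in [23], and the variable $z=n^{1/j}$, which regularizes the vacuum boundary as in [24]. The metric is
$$ds^2=-h^{-2}dt^2+\Gamma^{-2}(dR-U\,dt/h)^2+R^2d\Omega^2 .$$
Since $e_0=h\partial_t+U\partial_R$, equations (2.1) and (2.2) become
$$\begin{aligned}
hz_t+Uz_R+(z/j)(U_R+2U/R)&=0,\\
hU_t+UU_R+j\Gamma^2(c^2/z)z_R+F/(2R^2)+pR/2&=0,\\
hF_t+UF_R+pR^2U&=0.
\end{aligned}\tag{4.1}$$
The constraint function $\mathcal C_1=F_R-\rho R^2$ satisfies $\partial_t\mathcal C_1+\partial_R(U\mathcal C_1/h)=0$, so the constraint propagates.

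By (E3), $c^2/z^2$ is smooth and positive, including at $z=0$. Multiplying the first equation by $j^2\Gamma^2c^2/z^2$ makes (4.1) symmetric hyperbolic. Its characteristic speeds are $U/h$ and $(U\pm c\Gamma)/h$, whereas light moves with speeds $(U\pm\Gamma)/h$. A null curve is therefore spacelike for this system.

Near the center, we replace the last equation by $F_t=-nR^2U$. This is equivalent under the constraint, which it also preserves. The system is then symmetric hyperbolic on $\mathbb R^3$ for the unknowns $z$, $U\mathbf x/R$ and $F\mathbf x/R^3$.

An initial datum consists of a slice $\Sigma:\ t=\theta(R)$ and the values of $z$ and $U$ on it. The constraint gives
$$F=\int_0^RR^2\Big(\rho-nU\frac{d\theta}{dR}\Big)dR .$$
For radii $R_b<R_c$, let $\mathcal X$ be the set of smooth even triples $(z,U/R,\theta)$ on $[0,R_c]$ with the following properties:

- $z\ge0$, and $z=0$ for $R\ge R_b$;
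- $\Sigma$ is spacelike;
- $F<R$ for $R>0$, so that no sphere is trapped.

We give $\mathcal X$ the $C^\infty$ topology. Beyond $R_c$, we continue $\Sigma$ as an asymptotically flat slice of the Schwarzschild exterior. In the vacuum region, $U$ only fixes the coordinates.

### B. Open sets leading to each outcome

We shall prove the following result.

**Theorem 3.** *For suitable $R_b$ and $R_c$, there are a datum in $\mathcal X$, an open neighborhood $\mathcal U$ of it, and a continuous function $\Phi:\mathcal U\to\mathbb R$ vanishing at it, with the following properties.*

*(a) Every datum in $\mathcal U$ forms an asymptotically dust-like, locally naked central singularity. No shock or shell crossing occurs before $\mathcal H$.*

*(b) If $\Phi>0$, the singularity is globally naked, and future null infinity is incomplete.*

*(c) If $\Phi<0$, the singularity lies inside a black hole, and future null infinity is complete.*

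*(d) The open sets $\{\Phi>0\}$ and $\{\Phi<0\}$ are nonempty, and their union is dense in $\mathcal U$.*

*The core.* Measuring lengths in units of $\Lambda$ multiplies $n$, $\rho$ and $p$ by $\Lambda^2$. In these units, $\varepsilon$ involves only physical densities above $n_0/\Lambda^2$. Thus $\varepsilon\to0$ as $\Lambda\to0$, while the constants in (E2) stay fixed.

Take the initial density and velocity of any background from Section III A. For small $\Lambda$, they give a stable solution, in the sense of Section III D, for our fixed fluid. Choose a time $t_1>t_0$ such that $F<R$ on $\mathcal H$ up to $t_1$.

*The envelope.* Along any outgoing ray, $R$ and $F$ obey
$$\frac{dR}{dt}=\frac{U+\Gamma}{h},\qquad\frac{dF}{dt}=\frac{R^2(\rho\Gamma-pU)}{h}. \tag{4.2}$$
Consequently,
$$\frac{d}{dt}(R-F)=\frac{R-F}{hR(\Gamma-U)}-\frac{R^2(\rho\Gamma-pU)}{h}. \tag{4.3}$$
For $U<0$, the sign of $R-F$ is conserved in vacuum, and any matter makes a zero value negative.

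We continue $\mathcal H$ by prescribing $z(t)\ge0$ and $U(t)<0$ for $t\ge t_1$ and solving (4.2). These functions agree with the core values near $t_1$. Fix times $t_1<t_2<t_3$, and take $z=z_1+\vartheta z_2$, with both terms vanishing for $t\ge t_2$. The function $z_1$ cuts off the core density so quickly that $R-F$ stays positive when $\vartheta=0$. The function $z_2\ge0$ is a nonzero bump supported after $t_1$.

While $R\ge F$, we have $|U|\le\Gamma\le1+|U|$. Hence
$$0\le dR/dt\le1/h(0),\qquad dF/dt\ge R(t_1)^2\rho\,|U| .$$
So $R-F$ cannot stay positive when $\vartheta$ is large. Let $\vartheta_*$ be the first value for which it fails to stay positive on $[t_1,t_3]$. By continuity and (4.3), at $\vartheta_*$ we have $R\ge F$ throughout and $R=F$ at $t_3$.

*The initial slice.* Solve (4.1) on both sides of the null curve with $\vartheta=\vartheta_*$, continued slightly past $t_3$. The last equation of (4.1), together with (4.2), gives $\mathcal C_1=0$ on the curve. By uniqueness, the solution agrees with the core near $t_1$. We obtain a solution on a cap around the singularity and on a neighborhood of the extended ray $\mathcal H$.

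By (3.8), this region contains the wedge between $\mathcal H$ and a ray leaving the center shortly before $t_0$. The earlier rays in the wedge end in vacuum with $R>F$. By (4.3), they have $R>F$ everywhere away from the center.

Choose in the wedge a spacelike curve $\Sigma$ that is regular at the center and ends beyond the flow line through $\mathcal H(t_3)$. Such a curve is obtained by letting the retarded time decrease slowly outwards. Since $R>F$, the radius increases along it. Let $R_c$ be its final radius. Choose $R_b$ beyond the matter, on a flow line that crosses $\mathcal H$ before $t_3$. This defines the reference datum in $\mathcal X$.

*Nearby data.* Take a small level curve $\mathcal S=\{v=\bar v,\ |y|\le Y\}$ to the future of $\Sigma$. Consider also the outgoing rays from $\mathcal S$ up to time $t_3$. All characteristics are timelike, and in the core they stay in the domain, with $v$ increasing towards the past. Backward characteristics from $\mathcal S$ and from these rays therefore reach $\Sigma$ within a compact regular region.

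By Cauchy stability, nearby data have nearby solutions on that region. By Section III D, each of them has a stable dust-like singularity and its own ray $\mathcal H$.

This ray cannot leave the cap through its side, so it crosses $\mathcal S$. From there it stays close to the reference ray through the same point. By (3.8), that reference ray is close to the reference $\mathcal H$ when $\bar v$ is small. The perturbed $\mathcal H$ thus leaves the matter before $t_3$. This proves (a) on a neighborhood $\mathcal U$.

Define $\Phi$ as the value of $R-F$ on $\mathcal H$ at $t=t_3$. Repeating the last argument around any datum in $\mathcal U$, with $\bar v$ arbitrarily small, shows that $\Phi$ is continuous.

*The outcomes.* Outside the matter the spacetime is Schwarzschild, by Birkhoff's theorem.

If $\Phi>0$, then $\mathcal H$ reaches null infinity at a finite retarded time. The region before $\mathcal H$ is a globally hyperbolic development of $\Sigma$. It is maximal, because the past of any timelike curve approaching $\mathcal H$ or the singularity contains points of arbitrarily large curvature. So $\mathcal H$ is the Cauchy horizon, and null infinity ends there. This proves (b).

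If $\Phi<0$, then by (3.8) a ray leaving the regular center shortly before $t_0$ also enters the vacuum with $R<F$. The singularity lies to the future of this ray, and hence inside a black hole. The region before the ray contains the future of the Schwarzschild exterior, with its complete null infinity. This proves (c).

For $\vartheta$ slightly below $\vartheta_*$, solve (4.1) backwards from the corresponding null curve. The core is unchanged. By Cauchy stability, the datum induced on $\Sigma$ lies in $\mathcal U$, and it has $\Phi>0$.

Now take a datum with $\Phi=0$ whose density vanishes near $R_b$. Add a small bump to $z$ in the empty layer just inside $R_b$. In vacuum all characteristics are flow lines, so the solution inside the bump is unchanged. The ray $\mathcal H$ reaches the new matter with $R=F$, and (4.3) gives $\Phi<0$.

The reference datum is of this kind, so $\{\Phi<0\}$ is nonempty. Data whose density vanishes near $R_b$ are dense in $\mathcal X$, since $z$ vanishes to infinite order there. Hence the closed set $\{\Phi=0\}$ has empty interior. This proves (d) and completes the proof of Theorem 3.

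### C. Measure of the two sets

Every Borel measure of full support on $\mathcal X$ gives positive measure to both sets in Theorem 3(d). For an example, put $z=\xi^2$, draw the smooth functions $(\xi,U/R,\theta)$ from a Gaussian measure of full support, with $\xi=0$ for $R\ge R_b$, and restrict to $\mathcal X$. The resulting measure has full support, because $z$ is the limit as $\eta\downarrow0$ of the squares $\psi^2(z+\eta)$ whenever a cutoff $\psi$ equals one on the support of $z$.

Both outcomes are therefore generic in the sense of [6], now for Cauchy data of a single matter model. Within $\mathcal U$, the alternative between them is also generic in the stronger sense of holding on an open dense set. We do not claim that the critical set has measure zero.

## V. Equation of state

We finally show that (S) cannot be weakened.

**Theorem 4.** *Let the fluid satisfy (E1) and (E2). If some smooth solution is asymptotically dust-like, then (S) holds.*

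Let subscripts $0$ and $2$ denote the coefficients of $1$ and $|y|^2$ at the center. Write $Z=\zeta y+O(|y|^3)$, so that $\zeta\to2\chi$, and put $\kappa=2\chi\sqrt m$. Let $\lambda=d\log c^2/d\log n$ at the center, which is bounded by (E2). There $n=f(0)e^{3s}$, and so
$$d\mu_0/ds=(\tfrac12+3\lambda)\mu_0. \tag{5.1}$$

At the center, (2.9) and $p\le\rho$ show that $P$ and $h$ are bounded. Hence $\ell_0\to0$, and (2.8) gives $B_0=-(5\kappa+o(1))\mu_0$. Integrate
$$(d/ds+1)(A_0-M_0)=2B_0$$
over unit intervals. This gives $\int_s^{s+1}\mu_0\to0$, and then (5.1) gives $\mu_0\to0$. It follows that $c\to0$, $P_0\to0$ and $P_2=O(c^2)=o(\mu_0)$.

We now expand (2.8) to second order in $y$. Up to $o(1)$ errors in the coefficients,
$$J=1+\kappa|y|^2,\qquad\Gamma^2=1,\qquad\tilde\mu/\mu_0=1-\lambda\kappa|y|^2,$$
and the bracket in (2.8) equals $-5\kappa+\frac72\kappa^2|y|^2$. Therefore
$$(\Gamma^2B/J)_2=\kappa^2\mu_0\big(\tfrac{17}2+5\lambda+o(1)\big).$$
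Equations (2.7) give
$$\begin{aligned}
(d/ds+\tfrac32)M_2&=o(\mu_0),\\
(d/ds+\tfrac52)A_2&=M_2+\kappa^2\mu_0\,(17+10\lambda+o(1)),\\
d\zeta/ds&=-A_0^{-3/2}A_2+o(\mu_0).
\end{aligned}$$

Suppose that $I(s)=\int^s\mu_0\,ds$ diverges. Then $\int^s|M_2|=o(I)$ and $\int^s|A_2|=O(I)$. By (5.1), $\int^s\lambda\mu_0=-I/6+O(1)$. Integrating the last two equations, we obtain
$$\int^sA_2\,ds=\Big(\frac{92}{15}\kappa^2+o(1)\Big)I,\qquad\zeta=-\Big(\frac{92}{15}\,\frac{\kappa^2}{m^{3/2}}+o(1)\Big)I .$$
This contradicts $\zeta\to2\chi$. Thus $I$ converges, which is (2.3), and Theorem 4 is proved.

The last formula shows the physical effect. Pressure delays the center relative to neighboring shells, and (S) says that the accumulated change in $\chi$ is finite.

Conditions (E2) and (S) restrict only the high-density limit. They hold for the following laws at large $\rho$:

- the Hagedorn law $p=p_0+\rho_0\log(\rho/\rho_0)$, whose homogeneous collapse was studied in [25];
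- polytropic laws $p=p_0+p_1\rho^\gamma$, with $p_1>0$ and $0<\gamma<5/6$;
- bounded laws $p=p_0-p_1\rho^{-\gamma}$, with $p_1,\gamma>0$.

For $p=\rho^{5/6}(\log\rho)^{-\beta}$, condition (S) holds exactly when $\beta>1$. Any law satisfying (E1) and (E3) on a bounded range of densities, however large, can be continued by one of these tails. Theorem 3 then applies to it.

## VI. Concluding remarks

The generic LTB singularity does not depend on the absence of pressure. Within the class (E1)–(E2), it persists exactly when (S) holds. For each such fluid with a regular vacuum limit, globally naked singularities are as generic as black holes, in the sense of open sets of positive measure. The weak and strong forms of cosmic censorship both fail for these fluids within spherical symmetry, the latter because the metric extends smoothly across $\mathcal H$.

Two limitations should be stated. First, all our perturbations are spherical, and we make no claim about non-spherical ones. Second, (S) excludes linear equations of state and polytropic exponents $\gamma\ge5/6$. For these, Theorem 4 rules out only the dust profile. Naked singularities with other profiles exist for small linear pressure [10, 11], and their stability is not decided by our argument.
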